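# Exact minimax rates for nonparametric mixtures and Gaussian empirical Bayes

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the results

Anaya-Izquierdo and Marriott approximate mixtures using the span of finitely many derivatives of the kernel, on which the log-likelihood is concave. Their approximation theorems concern vanishingly small mixing. The question behind their work is larger: **how many parameters does an unknown mixing distribution cost, and does maximum likelihood pay only that price?**

We answer this up to constant factors, without assuming small mixing. We also determine the optimal regret in Robbins's Gaussian empirical Bayes problem.

### Notation

Throughout, $n$ is large and
$$L=\log n,\qquad k=L/\log L,\qquad H^2(f,g)=\int(\sqrt f-\sqrt g)^2 .$$
Let $\phi_\theta$ be the $N(\theta,I_d)$ density, $\phi=\phi_0$, and $f_G=\int\phi_\theta\,dG(\theta)$. We observe $X_1,\dots,X_n$ i.i.d. from $f_G$. The Kiefer–Wolfowitz nonparametric maximum likelihood estimator (NPMLE) $\hat G$ is any maximizer of the likelihood over **all** priors on $\mathbb R^d$.

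For $X=\theta+Z$ with $\theta\sim G$ and $Z$ standard normal, the Bayes rule is $t_G(x)=x+\nabla\log f_G(x)$. The regret of a rule $t$ is
$$\operatorname{Reg}_G(t)=\mathbb E|t(X)-\theta|^2-\mathbb E|t_G(X)-\theta|^2=\int|t-t_G|^2f_G .$$

Let $B_r$ be the centered ball of radius $r$, and fix $b>0$. For $0<\alpha<\infty$, let $\mathcal G_\alpha$ be the priors with $\int e^{(|\theta|/b)^\alpha}dG\le2$. Let $\mathcal G_\infty$ be the priors on $B_b$. Constants depend only on $d,\alpha,b$, or in Theorem C on the family and its parameter set.

### Best previous results

Attributions are from memory; I could not search the literature.

**Density estimation.** Following Ghosal and van der Vaart (2001), Zhang (2009) and Saha and Guntuboyina (2020) bounded the $H^2$ risk of the NPMLE by $L^{d+1}/n$ for bounded or subgaussian priors. The known lower bounds are $L^d/n$ for subgaussian priors (Kim 2014; Kim and Guntuboyina 2022) and $k/n$ for bounded priors with $d=1$ (Polyanskiy and Wu 2021). Jia, Polyanskiy and Wu (2023) expressed the minimax rate through a local entropy whose order remained open. The best upper bound I recall for bounded priors with $d=1$ is $k^{3/2}/n$, attributed to Nie and Wu.

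**Empirical Bayes.** For $d=1$, Polyanskiy and Wu (2021) proved regret lower bounds $k^2/n$ (bounded priors) and $L^2/n$ (subgaussian priors). Jiang and Zhang (2009) gave the upper bound $L^5/n$. Chen and Wu (2026) proved $\operatorname{Reg}\lesssim H^2\log(1/H)/\log\log(1/H)$ for bounded priors, with extensions to exponential tails. The resulting rates inherit the gap in density estimation.

### New results

Define

| Priors | $N_n$ | $\kappa_n$ |
|---|---|---|
| $2<\alpha\le\infty$ (includes bounded) | $(\log n/\log\log n)^d$ | $\log n/\log\log n$ |
| $0<\alpha\le2$ (includes subgaussian) | $(\log n)^{d/\alpha+d/2}$ | $\log n$ |

**Theorem A.** For every $d\ge1$ and $\alpha\in(0,\infty]$,
$$\inf_{\hat f}\sup_{G\in\mathcal G_\alpha}\mathbb EH^2(\hat f,f_G)\ \asymp\ \sup_{G\in\mathcal G_\alpha}\mathbb EH^2(f_{\hat G},f_G)\ \asymp\ \frac{N_n}{n}.$$
Thus the NPMLE, with no tuning, attains the minimax rate on all these classes simultaneously.

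**Theorem B.** For every $d\ge1$ and $\alpha\in(0,\infty]$, with $\hat t$ ranging over rules learned from $X_1,\dots,X_n$,
$$\inf_{\hat t}\sup_{G\in\mathcal G_\alpha}\mathbb E\operatorname{Reg}_G(\hat t)\asymp\frac{\kappa_nN_n}{n}.$$

**Theorem C.** Consider any $d$-dimensional natural exponential family, mixed over a compact subset $\Theta$ of the interior of its natural parameter space. The NPMLE over priors on $\Theta$ has $H^2$ risk $O(L^d/n)$. For the six univariate families with quadratic variance function, and $\Theta$ a nondegenerate interval, it attains the minimax rate, which is

- $1/n$ for the binomial family;
- $k/n$ for the normal and Poisson families;
- $L/n$ for the gamma, negative binomial and hyperbolic secant families.

The binomial case is elementary. The Poisson case is due to Polyanskiy and Wu, and to Jana, Polyanskiy and Wu.

The main tool is an inequality with no regularity assumptions. Let $X_1,\dots,X_n$ be i.i.d. with any density $p$ on any $\sigma$-finite measure space. Write $\ell(u)=\sum_i\log(u/p)(X_i)$.

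**Theorem D.** For an $m$-dimensional linear space $V$ of integrable functions, put
$$\Xi_V=0\vee\sup_{u\in V,\ u\ge0}\Big\{\ell(u)-n\Big(\int u-1\Big)+\frac n{24}H^2(u,p)\Big\}.$$
Then $\mathbb Ee^{\Xi_V/3}\le e^{2m}$. In particular, $\mathbb E\Xi_V\le6m$ and $\mathbb P(\Xi_V>6m+3t)\le e^{-t}$.

So maximum likelihood in any correctly specified model contained in $V$ has $H^2$ risk at most $144m/n$. This includes the fibers of local mixture models, up to their hard boundary.

## 2. Proof of Theorem D

The proof combines half-power likelihoods, familiar from Bayesian consistency theory, with the shrinking argument used by Blum and Kalai for universal portfolios. Related $m/n$ bounds for exp-concave losses (Koren–Levy; Puchkin–Zhivotovskiy) assume boundedness or Lipschitz conditions.

After deleting a null set, the $L^1$ norm is a norm on $V+\mathbb Rp$. The probability densities in this space form a compact convex set $K\ni p$ of affine dimension at most $m$. Put $D(f)=nH^2(f,p)$ and
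$$\Xi=\sup_{f\in K}\{\ell(f)+D(f)/12\}\ge0 .$$
For $u=sf$ with $f\in K$ and $s>0$, we have
$$s-1-\log s\ge(\sqrt s-1)^2,\qquad H^2(u,p)\le2H^2(f,p)+2(\sqrt s-1)^2 .$$
Hence $\Xi_V\le\Xi$. We may assume $K\ne\{p\}$.

Let $\Pi$ be the probability measure on $K$ with density proportional to $e^{-D/4}$ with respect to Lebesgue measure on the affine hull. Write $\bar h=(h+p)/2$, and set
$$I_1=\int e^{\ell(h)/2+D(h)/2}\,\Pi(dh),\qquad I_2=\int e^{-\ell(\bar h)-D(h)}\,\Pi(dh).$$
Both have expectation at most 1, because
$$\int\sqrt{hp}=1-\tfrac12H^2(h,p),\qquad \int\frac{p^2}{\bar h}=1+\int\frac{(p-h)^2}{2(p+h)}\le1+H^2(h,p).$$

Fix $f\in K$. The map $h\mapsto g_h=\frac34f+\frac14\bar h$ sends $K$ into itself and scales lengths by $1/8$. Restricting the integral $I_1$ to its image gives
$$I_1\ge8^{-m}\int\exp\{\ell(g_h)/2+D(g_h)/4+D(h)/4\}\,\Pi(dh).\tag{1}$$

Concavity gives $\ell(g_h)\ge\frac34\ell(f)+\frac14\ell(\bar h)$. Convexity of $H^2$ and the triangle inequality give
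$$nH^2(f,g_h)\le\tfrac n8H^2(f,h)+\tfrac18D(f)\le\tfrac38D(f)+\tfrac14D(h).$$
Since $D(f)\le2D(g_h)+2nH^2(f,g_h)$, it follows that $D(g_h)\ge D(f)/8-D(h)/4$. The exponent in (1) is therefore at least
$$\tfrac38\{\ell(f)+D(f)/12\}+\tfrac18\{\ell(\bar h)+D(h)\}.$$

Apply Jensen's inequality to $y\mapsto y^{-1/8}$ and take the supremum over $f$. This yields $e^{3\Xi/8}\le8^mI_1I_2^{1/8}$. By Hölder's inequality,
$$\mathbb Ee^{\Xi/3}\le8^{8m/9}\,\mathbb E\big[I_1^{8/9}I_2^{1/9}\big]\le e^{2m}.\qquad\blacksquare$$

**Corollary 1.** Simultaneously for all densities $g$ that have a majorant $u\in V$ with $\int u\le1+1/n$,
$$\ell(g)+\frac n{48}H^2(g,p)\le\Xi_V+2 .$$

*Proof.* Use $\ell(g)\le\ell(u)$, the bound $H^2(g,u)\le\int(u-g)\le1/n$, and the triangle inequality. ∎

## 3. Local mixtures as majorants

We use local mixtures at several centers, a device also studied by Maroufy and Marriott. Taylor remainders are bounded by
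$$\sum_{j\ge q}|y|^j/j!\le\rho^{-q}e^{\rho|y|}\qquad(\rho\ge1).\tag{2}$$

Put $M=b(10L)^{1/\alpha}$, so that $M=b$ when $\alpha=\infty$, and put $R=M+5\sqrt L$. When $\alpha>2$, write $\eta=1/2-1/\alpha>0$.

**Lemma 2.** There is a space $W_0$ of dimension $O((R\sqrt L)^d)$ such that every $g=f_G$ with $G$ supported on $B_R$ has a majorant $g^+\in W_0$ satisfying
$$\|g^+-g\|_1+\|g^+-g\|_\infty\le n^{-10}.$$
If $\alpha>2$, the same holds for priors on $B_M$ with a space of dimension $O(k^d)$.

*Proof.* For $|\theta-c|\le s$, write
$$\phi_\theta(x)=e^{-|\theta-c|^2/2}\phi_c(x)e^{(\theta-c)\cdot(x-c)}.$$
Replace the last exponential by its Taylor polynomial of degree $q$. By (2), the error is at most
$$\rho^{-q}e^{\rho^2s^2}e^{-|x-c|^2/4}.\tag{3}$$
Adding the function (3) to the approximation gives a majorant of $\phi_\theta$. For each center $c$, these majorants lie in a space of dimension $O(q^d)$. Integrate them against $G$.

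For the first claim, use $O((R/\sqrt L)^d)$ centers, with $s=\sqrt L$, $\rho=2$ and $q=\lceil CL\rceil$. For the second, use $c=0$, $s=M$, $\rho=\sqrt L/M$ and $q=\lceil Ck\rceil$. ∎

**Upper bounds in Theorem C.** Write $f_\theta$ for the members of the family. Choose $s>0$ with $\sup_{c\in\Theta}\int f_ce^{2s|x|}<\infty$, and cover $\Theta$ by finitely many balls of radius $s$ centered in $\Theta$. The same construction has error at most $C2^{-q}f_ce^{2s|x|}$. Taking $q=\lceil CL\rceil$ gives majorants as in Corollary 1, in dimension $O(L^d)$. The NPMLE has $\ell\ge0$, so its risk is $O(L^d/n)$.

For the normal family, use Lemma 2 instead. For Poisson means at most $a$, use the span of all functions supported on $\{0,\dots,q\}$ and of $1_{x>q}\,a^x/x!$, with $q=\lceil Ck\rceil$. For the binomial family, use all functions on the finite sample space. ∎

**Reduction to priors on $B_M$.** For $G\in\mathcal G_\alpha$ we have $G(B_M^c)\le2n^{-10}$. Let $G'$ be $G$ conditioned on $B_M$. The sample laws under $G$ and $G'$ differ by at most $2n^{-9}$ in total variation, and $H^2(f_G,f_{G'})\le4n^{-10}$. The Bayes risk of $G$ is at least $G(B_M)$ times that of $G'$, so
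$$\operatorname{Reg}_G(t)\le\operatorname{Reg}_{G'}(t)+\mathbb E\big[|t(X)-\theta|^2;\,|\theta|>M\big].$$
Each rule used below satisfies $\sup_x|t(x)|\le M$ or $\sup_x|t(x)-x|\le3\sqrt L$. For such rules the regret is at most a power of $L$, and the last term is $O(n^{-2})$ by Cauchy–Schwarz.

It therefore suffices to prove the upper bounds uniformly for
$$p=f_{G_0},\qquad G_0(B_M)=1.$$
We assume this through Section 5. In particular, $\mathbb P(|X|>R)\le n^{-10}$.

**Upper bound in Theorem A for $\alpha\le2$.** The NPMLE is supported in the convex hull of the data, since projecting outside mass onto that hull increases the likelihood. With probability at least $1-n^{-9}$ it is thus supported on $B_R$. Corollary 1 then gives, for every $\alpha$,
$$nH^2(f_{\hat G},p)\le48(\Xi_{W_0}+2).\tag{4}$$
For $\alpha\le2$ we have $\dim W_0\lesssim N_n$, as required. ∎

## 4. Upper bound in Theorem A for $\alpha>2$

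Here (4) gives only $L^d/n$, because the NPMLE may place atoms at distance of order $\sqrt L$. We show that near the truth the model has smaller effective dimension.

Let $\mathcal H$ be the set of $g=f_G$ with $G(B_R)=1$ and $H^2(g,p)\le C_1L^d/n$. By (4), we can choose $C_1$ so that $f_{\hat G}\in\mathcal H$ with probability $1-O(n^{-2})$.

Put $S=M\sqrt L$, so that $\sqrt L\lesssim S\lesssim L^{1-\eta}$. The symbol $\Lambda$ denotes a factor $e^{CS}$, where $C$ may change from line to line but does not depend on the constant $C_2$ below. It absorbs all powers of $L$. Define
$$U(x)=\max\{n^{-1/2}e^{-|x|^2/4},\ n^{-1}\}.$$

**Lemma 3.** Fix $C_2>0$ and put $\varepsilon=e^{-C_2S}$. There is a space $V$ of dimension $O(k^d)$ such that each $g\in\mathcal H$ has some $v\in V$ with $|g-v|\le\varepsilon U$ everywhere.

*Proof.* Let $g=f_G\in\mathcal H$ and $T=\sqrt{2L}$. Then $U=1/n$ exactly on $\{|x|\ge T\}$. Put
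$$A(\theta)=\sup_x\frac{\phi_\theta(x)}{U(x)},\qquad \pi(\theta)=\int_{|x|>T}\phi_\theta .$$

*Step 1: distant atoms.* We have
$$\int\pi\,dG\le2\int_{|x|>T}p+2H^2(g,p)\le\Lambda/n,\qquad \sup_{|x|\ge T}\phi_\theta(x)\le\Lambda\pi(\theta).\tag{5}$$
For the second bound, note that the supremum is attained within distance $T$ of $\theta$. On an adjacent unit ball outside $B_T$, the function $\phi_\theta$ is at least $e^{-2T-2}$ times that supremum.

Next,
$$e^{|x|^2/4}\phi_\theta(x)=(2\pi)^{-d/2}e^{|\theta|^2/2}e^{-|x-2\theta|^2/4}.\tag{6}$$
So if $|\theta|\ge T/2$, the ratio $\phi_\theta/U$ has no critical point in $\{|x|<T\}$, and $A(\theta)\le\Lambda n\pi(\theta)$. Hence
$$\int_{|\theta|\ge T/2}A\,dG\le\Lambda.\tag{7}$$

*Step 2: the remaining atoms.* Let $G_1$ be the restriction of $G$ to $\{|\theta|<T/2\}$. We claim that
$$\int e^{|x|^2/4}|f_{G_1}-p|\le\Lambda n^{-1/2}.\tag{8}$$

On $B_T$, write $\Delta=\sqrt g-\sqrt p$. By (7),
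$$|f_{G_1}-p|\le\Lambda U+2\sqrt p\,|\Delta|+\Delta^2 .$$
There we have $e^{|x|^2/4}U=n^{-1/2}$, $e^{|x|^2/4}\sqrt p\le\Lambda$ and $e^{|x|^2/4}\le\sqrt n$. Cauchy–Schwarz bounds this part of (8).

For $|\theta|<T/2$, the Gaussian (6) is centered inside $B_T$. Its integral outside $B_T$ is at most $CT^d$ times its maximum on the sphere $|x|=T$. By (5), this is at most $\Lambda\sqrt n\,\pi(\theta)$. Integrating against $G_1$ and $G_0$, and using (5) for both, completes the proof of (8).

*Step 3: moments.* For a unit vector $e$, the Hermite polynomials satisfy $\int He_j(e\cdot x)\phi_\theta(x)\,dx=(e\cdot\theta)^j$. Cramér's inequality states that $|He_j(y)|\le2\sqrt{j!}\,e^{y^2/4}$. Thus (8) gives
$$\int(e\cdot\theta)^j\,dG_1\le M^j+\Lambda\sqrt{j!/n}.$$

Let $j_0$ be the least even integer at least $k/\eta$. For $j\ge j_0$,
$$M^{2j}/j!\le(3M^2/j)^j\le L^{-\eta j}\le1/n.$$
For even $j$, the average of $(e\cdot\theta)^j$ over unit vectors $e$ is at least $cj^{-d}|\theta|^j$. Stirling's formula now yields
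$$\int(|\theta|^2/j)^{j/2}\,dG_1\le\Lambda n^{-1/2}e^{-j/2}\qquad(j\text{ even},\ j_0\le j\le L).\tag{9}$$

By (6), $A(\theta)\le\sqrt n\,e^{|\theta|^2/2}$. Apply (9) on each shell $j\le|\theta|^2<j+2$, sum over $j$, and add (7). This gives
$$\int_{|\theta|^2\ge j_0}A\,dG\le\Lambda.\tag{10}$$

*Step 4: approximation for $|\theta|^2<j_0$.* Use (3) with $c=0$, $s=|\theta|$, $\rho=2\sqrt{j_0}/|\theta|$ and $q=8j_0$. There is no error at $\theta=0$, and otherwise the error is at most
$$e^{-j_0}(|\theta|^2/j_0)^{j_0/2}e^{-|x|^2/4}.$$
By (9), its integral over these $\theta$ is at most $\Lambda e^{-j_0}U$. This is at most $\varepsilon U/2$ because $j_0/S\to\infty$. The dimension used is $O(k^d)$.

*Step 5: approximation for $|\theta|^2\ge j_0$.* Cover $B_R$ by $O((R/s)^d)$ balls of radius $s=\sqrt S$. For a center $c$, let $x_c$ maximize $\phi_c/U$. The function $\log(\phi_c/U)+|x|^2/4$ is a minimum of two concave functions, so it is concave. Therefore
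$$\phi_c(x)/U(x)\le A(c)e^{-|x-x_c|^2/4}.$$
For $|\theta-c|\le s$, write
$$\phi_\theta(x)=\frac{\phi_\theta(x_c)}{\phi_c(x_c)}\,\phi_c(x)\,e^{(\theta-c)\cdot(x-x_c)},$$
and truncate the last exponential at degree $q$. By (2), the error divided by $U(x)$ is at most
$$\frac{\phi_\theta(x_c)}{U(x_c)}\,2^{-q}e^{2s|x-x_c|-|x-x_c|^2/4}\le A(\theta)2^{-q}e^{4S}.$$
By (10), taking $q$ to be a large multiple of $S$ makes the integrated error at most $\varepsilon U/2$. The dimension used is $O((Rq/s)^d)=O((LS)^{d/2})=o(k^d)$. ∎

This approximation is too coarse in $L^1$ for Corollary 1, so we compare likelihoods directly.

**A good event.** Let
$$\Omega=\{x\in B_R:\ p(x)\ge L^{-2d}/n\},\qquad W=1_\Omega\cdot(W_0+V+\mathbb Rp),$$
and write $\|w\|^2=\int w^2/p$. All observations lie in $\Omega$ with probability $1-O(L^{-d})$. Also, with probability at least $1-L^{-d}$, every $w\in W$ satisfies
$$\Big|\sum_i\frac wp(X_i)-n\int w\Big|^2+\sum_i\frac{w^2}{p^2}(X_i)\le2nL^d(\dim W)\|w\|^2\le\Lambda n\|w\|^2.\tag{11}$$
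Indeed, the sum of the left side over an orthonormal basis of $W$ has mean at most $2n\dim W$. Markov's inequality and Cauchy–Schwarz then give (11).

Work on these two events and on $\{f_{\hat G}\in\mathcal H\}$.

**The comparison.** Put $g=(f_{\hat G}+p)/2\in\mathcal H$. Then
$$g\ge p/2,\qquad \ell(g)\ge0,\qquad H^2(f_{\hat G},p)\le16H^2(g,p).$$
Take $g^+$ and $v$ from Lemmas 2 and 3, and set
$$u=v1_\Omega,\qquad r=(g^+-v)1_\Omega,\qquad \gamma=\int_{\Omega^c}g .$$

On $B_R$ we have $p\ge\phi/\Lambda$. Hence $U\le\Lambda\sqrt{p/n}\le\Lambda p$ on $\Omega$. For $C_2$ large, it follows that
$$u\ge p/4\ \text{ on }\Omega,\qquad \|r\|+\|g1_\Omega-u\|\le\Lambda\varepsilon/\sqrt n.$$

Both $\log g$ and $\log p$ are $O(\sqrt L)$-Lipschitz on $B_{R+1}$. Averaging $g\le2p+2(\sqrt g-\sqrt p)^2$ over unit balls therefore gives $g\le\Lambda(p+1/n)\le\Lambda p$ on $\Omega$. Thus $\int_\Omega(g-p)^2/p\le\Lambda H^2(g,p)$, and so $\|u-p1_\Omega\|\le\Lambda/\sqrt n$.

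On $\Omega$ we have $r/u=r/p-r(u-p)/(up)$. By (11),
$$\sum_i\frac ru(X_i)-n\int r\le\Lambda\sqrt n\,\|r\|+\Lambda n\|r\|\,\|u-p1_\Omega\|\le\Lambda\varepsilon\le1,$$
again for $C_2$ large. Moreover,
$$0\le\ell(g^+)\le\ell(u)+\sum_i\frac ru(X_i),\qquad \int u\le1+n^{-10}-\gamma-\int r .$$
Together these give $\ell(u)-n(\int u-1)\ge n\gamma-2$. By the definition of $\Xi$,
$$n\gamma+\frac n{24}H^2(u,p)\le\Xi_{1_\Omega V}+2 .$$
Since $H^2(g,u)\le\gamma+1/n$, we obtain $nH^2(f_{\hat G},p)\lesssim\Xi_{1_\Omega V}+1$. By Theorem D, the right side has mean $O(k^d)$.

The excluded events contribute at most $O(L^{-d})\cdot C_1L^d/n+O(n^{-2})=O(1/n)$ to the risk. This proves the upper bound in Theorem A. ∎

## 5. Upper bounds in Theorem B

### 5.1 The case $\alpha>2$

We follow Chen and Wu's strategy of polynomial approximation and a weighted Bernstein inequality, and give a proof in every dimension.

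**Lemma 4.** If $\alpha>2$ and $G,G'$ are supported on $B_M$, then
$$\operatorname{Reg}_G(t_{G'})\lesssim kH^2(f_G,f_{G'})+n^{-2}.$$

*Proof.* Put
$$f=f_G,\quad g=f_{G'},\quad \psi=(g-f)/\phi,\quad w=2\phi^2/(f+g).$$
Norms in this proof are in $L^2(w)$. We have $\|\psi\|^2\le4H^2(f,g)$. Also $-\nabla\log w=x+t(x)$, where $t=t_{(G+G')/2}$ satisfies $|t|\le M$.

On $\{g\ge f/2\}$, use the identity $g(t_{G'}-t_G)=\phi(\nabla\psi-t_G\psi)$ and the bound $f\phi^2/g^2\le3w$. On the complement, use $f\le4w\psi^2$ and $|t_{G'}-t_G|\le2M$. This gives
$$\operatorname{Reg}_G(t_{G'})\lesssim\|\nabla\psi\|^2+M^2\|\psi\|^2.\tag{12}$$

We claim that polynomials $P$ of degree at most $q$, where $q\ge2$, satisfy
$$\|\partial_iP\|\lesssim(\sqrt q+M\log q)\|P\|.\tag{13}$$
Let $E_j$ be the polynomials of degree at most $j$ that are orthogonal to all those of degree less than $j$. For $P\in E_j$ we have $\langle x\cdot\nabla P,P\rangle=j\|P\|^2$. Integration by parts gives
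$$\int x\cdot(x+t)P^2w=(2j+d)\|P\|^2,\qquad\text{so}\qquad \big\||x|P\big\|\le(M+\sqrt{2j+d})\|P\|.$$

For $P\in E_j$ and $Q\in E_l$, the inner product $\langle\partial_iP,Q\rangle$ vanishes if $l\ge j$. If $l<j$, it equals $\langle(x_i+t_i)P,Q\rangle$.

The $x_i$ term is nonzero only for $l=j-1$, so it defines an operator of norm at most $M+\sqrt{2q+d}$. The $t_i$ term is the strictly triangular part of a block matrix of norm at most $M$. Dyadic splitting writes that part as a sum of $\lceil\log_2(q+1)\rceil$ direct sums of submatrices, each of norm at most $M$. This proves (13).

Let $P$ be the Taylor polynomial of degree $q=\lceil Ck\rceil$ of
$$\psi(x)=\int e^{\theta\cdot x-|\theta|^2/2}\,d(G'-G)(\theta).$$
Use (2) with $\rho=\sqrt L/M$, together with $w\le\phi\,e^{M|x|+M^2/2}$. For a constant $C'$ independent of $q$,
$$\|\psi-P\|+\|\nabla\psi-\nabla P\|\le\rho^{-q}e^{C'L}\le n^{-2}.$$
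Since $M^2\log^2q\lesssim k$, the lemma follows from (12) and (13). ∎

Let $\hat G_M$ be the NPMLE over priors on $B_M$. Lemma 2 and Corollary 1 give $\mathbb EH^2(f_{\hat G_M},p)\lesssim k^d/n$. By Lemma 4, its Bayes rule has expected regret $O(k^{d+1}/n)$, as required. ∎

### 5.2 The case $\alpha\le2$

Here (13) is too weak. We construct an estimator whose error depends on the Hilbert–Schmidt norm of differentiation instead of its operator norm.

**Periodization.** Let $Y$ be $X$ reduced modulo $2R$ in each coordinate, and let $F$ be its density on the torus $[-R,R)^d$. With $s=\nabla\log p$,
$$\nabla\log F(Y)=\mathbb E[s(X)\mid Y]=-\mathbb E[Z\mid Y].$$
For any bounded periodic $\sigma$, orthogonality gives
$$\operatorname{Reg}_{G_0}(x+\sigma)=\int F|\sigma-\nabla\log F|^2+O(n^{-2}).\tag{14}$$
Indeed, the last term is the minimum of $\mathbb E|\sigma(Y)-s(X)|^2$ over periodic $\sigma$. To bound it, take $\sigma=s1_{|s|\le n}$ on the cube, and use $\mathbb E|s(X)|^4\le\mathbb E|Z|^4$ and $\mathbb P(|X|>R)\le n^{-10}$.

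Jensen's inequality gives $e^{|\nabla\log F|^2/4}\le\mathbb E[e^{|Z|^2/4}\mid Y]\le C/F$. Put
$$\lambda=3\sqrt L,\qquad \tau=C_3L\lambda^d/n,\qquad s_\tau=\frac{\nabla F}{F\vee\tau}.$$
Then $|s_\tau|\le\lambda$, and $\log(F\vee\tau)$ is $\lambda$-Lipschitz. Since $\nabla^2\log F=\operatorname{Cov}(Z\mid Y)-I\succeq-I$, integration by parts gives
$$\int F|s_\tau-\nabla\log F|^2\le\int\nabla(F\wedge\tau)\cdot\nabla\log F\le d\tau(2R)^d\lesssim LN_n/n.\tag{15}$$
It remains to estimate $s_\tau$.

**A pilot weight.** Split the sample into halves, with empirical measures $\mathbb P_1,\mathbb P_2$ on the torus. With $|y|$ denoting torus distance from 0, set
$$K(y)=\lambda^de^{-2\lambda|y|},\qquad w=\tau+K*\mathbb P_1 .$$
Then $\log w$ is $2\lambda$-Lipschitz, and $\mathbb Ew\asymp K*(F\vee\tau)\asymp F\vee\tau$.

At each point, Bernstein's inequality bounds $\mathbb P(|w-\mathbb Ew|>\mathbb Ew/2)$ by $2e^{-cn\tau/\lambda^d}$. Choose $C_3$ large, take a union bound over a $1/\lambda$-net, and use the two Lipschitz bounds. With probability at least $1-n^{-9}$,
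$$c_0w\le F\vee\tau\le C_0w\quad\text{everywhere},\tag{16}$$
where $c_0,C_0$ do not depend on the prior. Condition on a first half for which (16) holds.

**Projection.** Let $V$ be the real trigonometric polynomials on the torus with frequencies $|\omega|\le C\sqrt L$. Then $\dim V\lesssim N_n$. The characteristic function of $X$ is bounded by $e^{-|\omega|^2/2}$. So, for $C$ large, some $F_1\in V$ approximates $F$ and its gradient uniformly within $n^{-10}$.

Use the inner product $\langle u,v\rangle=\int uv/w$. For an orthonormal basis $(e_j)$ of $V$, define
$$\tilde F=\sum_je_j\,\mathbb P_2(e_j/w).$$
Its mean is the orthogonal projection of $F$ onto $V$. By (16), its covariance operator is at most $(C/n)I$.

Let $D$ be the operator $\partial_i$ on $V$. Integration by parts gives
$$\langle(D+D^*)u,v\rangle=\langle u\,\partial_i\log w,v\rangle,$$
so $\|D+D^*\|_{\rm op}\le2\lambda$. The eigenvalues of $D^2$ are $-\omega_i^2$, whatever the inner product. Hence
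$$\|D\|_{\rm HS}^2=\tfrac12\|D+D^*\|_{\rm HS}^2-\operatorname{tr}D^2\lesssim LN_n .$$
The bias satisfies $\|\mathbb E\tilde F-F_1\|\le\|F-F_1\|\le n^{-9}$, and differentiation multiplies this by at most $\|D\|_{\rm HS}$. Therefore
$$\mathbb E\big[\|\nabla\tilde F-\nabla F\|^2+\lambda^2\|\tilde F-F\|^2\big]\lesssim LN_n/n.\tag{17}$$

**The rule.** Let $\hat s$ be $\nabla\tilde F/\max(\tilde F,\tau,c_0w)$, projected pointwise onto $B_\lambda$. By (16), the denominator differs from $F\vee\tau$ by at most $|\tilde F-F|$. Thus
$$F|\hat s-s_\tau|^2\lesssim\frac{|\nabla\tilde F-\nabla F|^2+\lambda^2|\tilde F-F|^2}{w}.$$
Failure of (16) costs $O(Ln^{-9})$. By (14), (15) and (17), the rule $x+\hat s(x)$ has expected regret $O(LN_n/n)$. ∎

## 6. Lower bounds

We use Assouad's method, as did Kim, Kim–Guntuboyina and Polyanskiy–Wu. One argument covers all our cases.

### 6.1 A general construction

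Let $f_\theta$ be the kernel. Suppose $G_0$ has atoms $\theta_0,\dots,\theta_N$, each of mass at least $n^{-1/8}$, with $N$ at most a power of $L$. Put $p=f_{G_0}$, and suppose that for all real $c_j$,
$$\max_j|c_j|\le n^{1/8}\Big(\int h^2/p\Big)^{1/2},\qquad h=\sum_jc_jf_{\theta_j}.\tag{18}$$

The functions $h/p$ with $\sum_j c_j=0$ form an $N$-dimensional subspace of $L^2(p)$. Choose an orthonormal basis $\psi_1,\dots,\psi_N$. In the Gaussian case, choose it so that the gradients are also orthogonal in $L^2(p)$.

For $\sigma\in\{\pm1\}^N$, put $z_\sigma=\delta\sum_j\sigma_j\psi_j$ with $\delta=1/(4\sqrt n)$. By (18), $p(1+z_\sigma)=f_{G_\sigma}$ for a prior whose masses are $1+o(1)$ times those of $G_0$, uniformly in $\sigma$. In particular, $\|z_\sigma\|_\infty=o(1)$.

Neighboring sign vectors give densities with $\chi^2$ divergence at most $8\delta^2=1/(2n)$. By Pinsker's inequality, their sample laws are within $1/2$ in total variation. Assouad's lemma then gives, for any orthogonal vectors $a_j$ in a Hilbert space and any estimator $\hat a$,
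$$\max_\sigma\mathbb E_\sigma\Big\|\hat a-\delta\sum_j\sigma_ja_j\Big\|^2\ge\frac{\delta^2}4\sum_j\|a_j\|^2 .$$

Uniformly in $x$ and $\sigma$,
$$\sqrt{f_{G_\sigma}}-\sqrt p=(\tfrac12+o(1))\sqrt p\,z_\sigma,$$
and in the Gaussian case $t_{G_\sigma}-t_{G_0}=(1+o(1))\nabla z_\sigma$. The $o(1)$ terms are negligible by the triangle inequality. So, over the priors $G_\sigma$,
$$\text{minimax }H^2\text{ risk}\gtrsim\frac Nn,\qquad \text{minimax regret}\gtrsim\frac1n\sum_j\int|\nabla\psi_j|^2p.\tag{19}$$

To bound the last sum, suppose $G_0$ is supported on $B_r$. The functions $\varphi_j=\psi_j\sqrt p$ are orthonormal in $L^2(dx)$, and integration by parts gives
$$\int|\nabla\psi_j|^2p=\int\Big[|\nabla\varphi_j|^2+\Big(\tfrac14|\nabla\log p|^2+\tfrac12\Delta\log p\Big)\varphi_j^2\Big].$$
Here $|x|^2\le2|\nabla\log p|^2+2r^2$ and $\Delta\log p\ge-d$. So for $0<\omega\le1$, the coefficient of $\varphi_j^2$ is at least $\omega^2|x|^2/8-\omega^2r^2/4-d/2$.

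The oscillator $-\Delta+\omega^2|x|^2/8$ has eigenvalues $\omega(2|\beta|+d)/\sqrt8$, indexed by multi-indices $\beta$. Its $N$ lowest eigenvalues sum to at least $c\omega N^{1+1/d}$. By the variational principle,
$$\sum_j\int|\nabla\psi_j|^2p\ge N\big(c\omega N^{1/d}-\omega^2r^2/4-d/2\big).\tag{20}$$

### 6.2 Gaussian mixtures with $\alpha\le2$

Let $r=b(L/16)^{1/\alpha}$ and $a=2\pi\sqrt{d/L}$. Give mass $n^{-1/8}$ to each nonzero point of $a\mathbb Z^d\cap B_r$, and the remaining mass to 0. Then $N\asymp(r\sqrt L)^d\asymp N_n$. Also $\int e^{(|\theta|/b)^\alpha}dG_0=1+o(1)$, so every $G_\sigma$ will lie in $\mathcal G_\alpha$.

For $\xi\in[-\pi/a,\pi/a]^d$,
$$\Big|\sum_jc_je^{i\xi\cdot\theta_j}\Big|\le e^{|\xi|^2/2}\|h\|_1\le n^{1/8}\Big(\int h^2/p\Big)^{1/2}.$$
The $c_j$ are the Fourier coefficients of this trigonometric sum, so (18) holds.

In (20), take $\omega=c'\sqrt L/r$ with $c'$ small. The right side is then at least a constant times $LN$. Now (19) gives the lower bounds of Theorems A and B for $\alpha\le2$.

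### 6.3 Quadratic variance families, and $\alpha>2$

Consider a family $f(x;\mu)$ with variance function $v_0+v_1\mu+v_2\mu^2$, where $v_2\ge0$. Fix an interval $[\mu_0,\mu_0+a]$ of permitted means, and let $\sigma_0^2$ be the variance at $\mu_0$. Define the local mixture scores
$$Q_j(x)=\frac{\partial_\mu^jf(x;\mu_0)}{j!\,f(x;\mu_0)}.$$
Morris (1982, *Natural exponential families with quadratic variance functions*) proved that
$$\mathbb E_\mu Q_j=\beta_j(\mu-\mu_0)^j,\qquad \beta_j=\frac{\prod_{i=0}^{j-1}(1+iv_2)}{j!\,\sigma_0^{2j}}.$$
Cauchy's estimate on a small complex disc around $\mu_0$ gives $|Q_j(x)|\le C^{j+1}e^{s|x|}$, with $s>0$ as small as we like. Hence $\mathbb E_\mu Q_j^2\le C^{j+1}$ throughout the interval.

Let $G_0$ be uniform on the means $\mu_i=\mu_0+ia/J$, $0\le i\le J$. The Lagrange polynomials for these nodes, expanded in powers of $\mu-\mu_0$, have absolute coefficient sums at most
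$$\frac{(1+a)^J(J/a)^J}{i!\,(J-i)!}\le C^J.$$
Replace each power $(\mu-\mu_0)^j$ by $Q_j/\beta_j$. This produces statistics $T_i$ with $\mathbb E_{\mu_l}T_i=1_{i=l}$ and
$$\max_l\,(\mathbb E_{\mu_l}T_i^2)^{1/2}\le\begin{cases}C^J,&v_2>0,\\ (CJ)^J,&v_2=0.\end{cases}$$

Since $c_i=\int T_ih$, Cauchy–Schwarz proves (18) with $J=\lfloor cL\rfloor$ when $v_2>0$, and with $J=\lfloor ck\rfloor$ when $v_2=0$. For the binomial family, (18) holds with two fixed atoms. Together with (19), this completes Theorem C.

Finally, consider Gaussian mixtures with $\alpha>2$. Take the product of these grids in a fixed cube so small that every prior on it lies in $\mathcal G_\alpha$. Products of the statistics $T_i$ prove (18) with $N\asymp k^d$, after decreasing $c$. With $r=O(1)$ and $\omega=1$, the right side of (20) is at least a constant times $k^{d+1}$. By (19), this completes Theorems A and B. ∎

## 7. Scope

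The rates hold for fixed $d$, and the dependence of the constants on $d$ is not optimized. Theorem A concerns the unconstrained NPMLE itself. The rules attaining Theorem B use $(\alpha,b)$; for bounded priors, the rule is simply the Bayes rule of the maximum likelihood prior in $\mathcal G_\infty$. I have not proved that the Bayes rule of the unconstrained NPMLE attains the exact regret rate.
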